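\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newenvironment{pf}[1][Proof]{\par\noindent{\em #1.} }{\hfill$\Box$\par\medskip}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\bK{\bar{K}}
\def\D{\Delta}
\def\La{\Lambda}
\def\Th{\Theta}
\def\cO{{\cal O}}
\def\hO{\hat{\cal O}}
\def\cA{{\cal A}}
\def\cB{{\cal B}}
\def\cH{{\cal H}}
\def\cI{{\cal I}}
\def\cQ{{\cal Q}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fn{\mathfrak{n}}
\def\fs{\mathfrak{s}}
\def\ra{\rightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}

\title{Iwasawa modules and Grothendieck's Hom-conjecture
for curves over infinite Galois extensions}
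\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

Grothendieck's anabelian conjecture says that the dominant maps to a
hyperbolic curve can be read off from fundamental groups together with
their Galois action. It is natural to ask how much of the Galois group
this requires. We will show that, over a number field, any non-trivial
closed normal subgroup suffices.

Let $L$ be a field of characteristic zero with absolute Galois group $G_L$.
Let $X$ be a smooth geometrically connected variety over $L$ and $Y$ a
hyperbolic curve over $L$, proper or not. Write $\D_X$ and $\D_Y$ for their
geometric profinite fundamental groups. A dominant morphism induces an open
homomorphism over $G_L$, defined up to conjugation, so there is a map
\begin{equation}\label{hom}
\Hom^{\rm dom}_L(X,Y)\ra \Hom^{\rm open}_{G_L}(\pi_1(X),\pi_1(Y))/\D_Y .
\end{equation}
The Hom-form of the conjecture asserts that it is bijective. After work of
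Nakamura and Tamagawa (see \cite{NTM}), Mochizuki proved this for subfields
of finitely generated extensions of $\Q_p$ (\cite{M1}, Theorem A). For
isomorphisms of curves, he could replace $\Q_p$ by the completion of its
maximal unramified extension (\cite{M2}, Theorem 4.12). Both theorems require
an algebraic extension of $\Q$ to have a finitely ramified place, which
excludes $\Q^{ab}$. Over fields of the latter kind, the results known to me
concern curves of genus zero and their configuration spaces \cite{HMT}.

\begin{thm}\label{t1}
Let $L$ be an algebraic extension of a number field $K$ whose normal closure
over $K$ is not algebraically closed. Then (\ref{hom}) is bijective for all
$X$ and $Y$.
\end{thm}

Since (\ref{hom}) fails to be bijective over $\bK$, this decides the
conjecture for every Galois extension of a number field. It holds over
$K^{ab}$, over the field of totally real numbers, and over the maximal
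solvable extension of $\Q$. In the last case, every decomposition group in
$G_L$ is trivial. More generally, we have

\begin{thm}\label{t2}
Let $K$ be a finitely generated field of characteristic zero, and let $L$ be
an algebraic extension with normal closure $L'$. If the image of $G_{L'}$ in
$\Out(\D_Y)$ is infinite, then (\ref{hom}) is bijective for all $X$.
\end{thm}

The proof uses a small quotient of the fundamental group. On a suitable
finite cover of $Y$ we choose a tower with group $T\simeq \Z_p^r$, and
consider its homology as a module over $\Z_p[[T]]$, as Ihara \cite{ihara} did
for the Fermat tower. A power series has few zeros among characters of finite
order. This forces the $G_{L'}$-equivariant maps between two such modules to
form a {\em finite-dimensional} space. The inertia groups of $K$ at $p$ act on
this space, although they need not meet $G_{L'}$, and we show that its
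Hodge--Tate weights are zero. So the argument runs
\begin{quote}
few zeros of power series $\Rightarrow$ compatibility with Hodge--Tate
decompositions $\Rightarrow$ a morphism of curves.
\end{quote}
In the last step, the plan of recovering a morphism from the canonical
embedding, with the help of Chern classes on covers, is Mochizuki's \cite{M1}.
Covers of degree prime to $p$ are also needed, and we make no claim about
pro-$p$ fundamental groups.

\medskip
Some conventions. Throughout, $K$ is finitely generated over $\Q$, $G=G_K$, and
$C=\mathbb{C}_p$. Covers are connected, finite and \'etale over $\bK$, and
(co)homology is geometric. For a curve $Y$, we write $Y^c$ for its smooth
compactification. For $Y$ proper, we put $V(Y)=H_1(Y,\Q_p)$. We enlarge $K$ by
finite extensions freely, intersecting subgroups of $G$ with the new $G$. Thus
any given cover may be assumed to be defined over $K$ and to have a rational
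base point, so that $G$ acts on its fundamental group.

\section{A metabelian quotient of the fundamental group}

Let $Y$ be a proper curve of genus $g_Y\geq 2$, with a surjection
$$\D_Y\ra T\simeq \Z_p^r,\qquad r\geq 2.$$
Let $Y_n$ be the cover with group $T/p^nT$. Put $\La=\Z_p[[T]]$, write $[t]$
for the element of $\La$ given by $t\in T$, and let $F$ be the fraction field
of $\La$. The maximal abelian pro-$p$ quotient of the kernel of $\D_Y\ra T$ is
the finitely generated $\La$-module
$$A_Y=\varprojlim H_1(Y_n,\Z_p)=H_1(Y,\La).$$
It is the middle homology of the cellular complex
$\La\ra\La^{2g_Y}\ra\La$. The entries of the first map generate the
augmentation ideal, so they are coprime. Hence $A_Y$ is torsion-free.

Let $V_n(Y)$ be the kernel of $V(Y_n)\ra V(Y)$. It is the rational Tate module
of an abelian variety, and is the summand of $V(Y_n)$ cut out by the non-trivial
characters of $T/p^nT$. Let $\La_n'$ be the corresponding factor of
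$\Q_p[T/p^nT]$. Since $T$ has no homology with coefficients in a non-trivial
character,
$$V_n(Y)=A_Y\otimes_{\La}\La_n'.$$
If $b\in A_Y$ maps to zero in every $V_n(Y)$, then $([t]-1)b=0$ for all $t$,
so $b=0$.

Now let a profinite group $N$ act continuously on $T$, and assume that
\begin{equation}\label{free}
\mbox{no open subgroup of $N$ fixes a non-zero element of $T$.}
\end{equation}
We will use a theorem of Monsky (\cite{monsky}, Theorem 2.6) in the following
form. If $P$ is a free $\Z_p$-module of finite rank and
$0\neq\xi\in\Z_p[[P]]$, there are finitely many non-zero $w_i\in P$ such that
every character of finite order vanishing on $\xi$ is trivial on some $w_i$.
It gives a rigidity statement of the kind found in \cite{chai}.

\begin{lem}\label{const}
We have $F^N=\Q_p$. Moreover, let $g\mapsto t_g$ be a continuous cocycle
$N\ra T$, and suppose some $f\in F^{\times}$ satisfies $g(f)=[t_g]f$ for all
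$g\in N$. Then the class of $t$ in $H^1(N,T)$ is torsion.
\end{lem}

\begin{pf}
We start with the second assertion. Write $f=a/b$ with $a,b\in \La$, and put
$$P=T\oplus T\oplus\Z_p,\qquad
\xi=a\otimes b\otimes 1-b\otimes a\otimes[1]\neq 0 .$$
For each $g$, the homomorphism $q_g(v,v',k)=gv+v'+kt_g$ from $P$ to $T$ sends
$\xi$ to zero. So every character of $T$ of finite order kills
$\prod_i([q_g(w_i)]-1)$. This product is therefore zero, and $q_g(w_i)=0$ for
some $i$.

Thus $N$ is covered by finitely many closed sets, one of which must contain a
coset $g_0N_1$ of an open subgroup. Let $w_i=(v,v',k)$ be the corresponding
vector. Subtracting the relation at $g_0$ from that at $g_0g$ gives
$$kt_g=v-gv\qquad (g\in N_1).$$
If $k=0$, then $v=0$ by (\ref{free}), and then $v'=0$, which is excluded. So
$k\neq 0$. The class of $t$ is torsion on $N_1$, and hence on $N$.

If $f=a/b$ is invariant, apply the same argument to $a\otimes b-b\otimes a$ on
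$T\oplus T$. Only the excluded case can occur, so this element is zero. That
is, $f\in\Q_p$.
\end{pf}

Suppose next that $N$ is a closed normal subgroup of a profinite group $H$
acting continuously on $T$. Let $M$ be a finitely generated torsion-free
$\La$-module with a continuous semi-linear action of $H$. Then $T\rtimes H$
acts on $M$.

\begin{prop}\label{fin}
Suppose $m\in M$ satisfies $gm\in[T]m$ for all $g\in N$. Then there is a closed
subgroup $\tilde H\subset T\rtimes H$, mapping isomorphically onto an open
subgroup of $H$, such that $m$ lies in a finite-dimensional
$\tilde H$-stable $\Q_p$-subspace $E\subset M\otimes\Q$.
\end{prop}

\begin{pf}
We may assume $m\neq 0$. Then $gm=[t_g]m$ for a unique continuous cocycle $t$,
and $m$ is fixed by $\tilde N=\{(-t_g,g)\}$. Let $E$ be the space of
$\tilde N$-invariants in $M\otimes\Q$, and let $\tilde H$ be the normalizer of
$\tilde N$. Since $F^N=\Q_p$, invariants that are independent over $\Q_p$ are
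independent over $F$, as one sees from a shortest relation. So $E$ is
finite-dimensional.

The map $\tilde H\ra H$ has kernel $T^N=0$. Its image is closed, and is the
stabilizer of the class of $t$ in $H^1(N,T)$. It remains to see that this
class has finite orbit. For $h\in H$, the line $F\cdot hm$ is a simple
semi-linear $N$-submodule of $M\otimes_\La F$, with cocycle $h\cdot t$. These
lines fall into finitely many isomorphism classes, because $M\otimes_\La F$
has finite length. By Lemma \ref{const}, isomorphic lines have cocycles
differing by a torsion class. Finally, the torsion subgroup of $H^1(N,T)$ is
$(T\otimes\Q_p/\Z_p)^N$, which is finite by (\ref{free}).
\end{pf}

\section{The Hodge--Tate map}

Let $B$ be an abelian variety over $K$ and $V=V_p(B)$. Let
$\fg\subset\End(V)$ be the Lie algebra of the image of $G$. For closed
subgroups $N$ and $H$ of $G$ we write $\fn$ and $\fh$ in the same way. These
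are ideals when the subgroups are normal. By Faltings (\cite{FW}, Chapter VI),
$\fg$ acts semi-simply, with commutant $\End(B_{\bK})\otimes\Q_p$. In
particular, $\fg$ is reductive and its ideals act semi-simply.

Each embedding $\tau:\bK\ra\bar\Q_p$ carries $K$ into a finite extension of
$\Q_p$. It determines an inertia group $I_\tau\subset G$ and a Hodge--Tate
decomposition
$$V\otimes C=(\Lie B\otimes_\tau C)(1)\oplus
(H^1(B,\cO)^*\otimes_\tau C).$$
We say the summands have weights $1$ and $0$, and write $\Th_\tau$ for the
projector onto the first. Note that $\Th_{\tau g}=g^{-1}\Th_\tau g$ for
$g\in G$. By Sen \cite{sen}, the Lie algebra of the image of $I_\tau$ is the
smallest $\Q_p$-subspace of $\End(V)$ whose $C$-span contains $\Th_\tau$. Thus
a $\Q_p$-linear map between $\fg$-subquotients of Tate modules commutes with
$\Th_\tau$ if and only if it commutes with an open subgroup of $I_\tau$.

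Fix an embedding $\bK\subset\mathbb{C}$, and let $c$ be the resulting complex
conjugation on $\bar\Q$. For each $\tau$, choose an embedding $\tau'$ that
agrees with $\tau c$ on $\bar\Q$.

\begin{lem}\label{conj}
$\Th_\tau+\Th_{\tau'}-1\in[\fg,\fg]\otimes C$.
\end{lem}

\begin{pf}
Write this element as $z+z'$, with $z'\in[\fg,\fg]\otimes C$ and $z$ in the
commutant $\End(B_{\bK})\otimes C$. For an endomorphism $\alpha$, let
$a\in\bar\Q$ be its trace on $\Lie B$. Then $\tr(\alpha\Th_\tau)=\tau(a)$,
while $\tr(\alpha|V)=a+c(a)$ by the complex Hodge decomposition. Also,
$\tr(\alpha z')=0$. So $\tr(\alpha z)=0$ for all $\alpha$. The trace form on
the semi-simple algebra $\End(B_{\bK})\otimes C$ is non-degenerate, so $z=0$.
\end{pf}

\begin{lem}\label{toric}
Suppose $B$ is semi-stable at an embedding $w:\bK\ra\bar\Q_\ell$, $\ell\neq p$,
and let $\sigma\in I_w$. Let $U\subset V\otimes C$ be a $\fg$-stable
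$C$-subspace on which $\sigma\neq 1$. Then both weights occur in $U$, for
every $\tau$.
\end{lem}

\begin{pf}
The space $U$ is the image of an idempotent
$\epsilon\in\End(B_{\bK})\otimes C$. Let $X_*$ be the cocharacter group of the
toric part of the reduction. The image of $\sigma-1$ lies in
$X_*\otimes\Q_p(1)$, so $\epsilon(X_*\otimes C)\neq 0$. The torus lifts to the
Raynaud extension, which embeds $X_*\otimes\bar\Q_\ell$ in
$\Lie B\otimes_w\bar\Q_\ell$ compatibly with endomorphisms. Comparing
multiplicities, $X_*\otimes\bK$ embeds in $\Lie B_{\bK}$ as a module over
$\End(B_{\bK})\otimes\bK$. Hence $\epsilon(\Lie B\otimes_\tau C)\neq 0$, and
weight $1$ occurs for every $\tau$. By Lemma \ref{conj}, the multiplicity of
weight $0$ at $\tau$ equals that of weight $1$ at $\tau'$.
\end{pf}

We now need an approximation lemma. It is a variant of the comparison between
completed and coherent cohomology in \cite{S3}, and the forms $\omega_a$ below
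make up the geometric Sen operator of the tower \cite{RC}.

Let $W$ be a smooth proper variety over $C$, viewed as an adic space, and fix
an isomorphism $\Z_p\simeq\Z_p(1)$. Let $\lambda$ be the projection from the
pro-\'etale site of $W$ to its underlying topological space. We use the
following results of Scholze (\cite{S1}, Sections 3--5, and \cite{S2},
Section 3).
\begin{itemize}
\item The map $H^i(W,\Z_p)\otimes\cO_C\ra H^i(W,\hO^+)$ is an almost
isomorphism.
\item There are functorial isomorphisms $R^i\lambda_*\hO\simeq\Omega^i$.
\item The sheaf $\cQ_m=\hO/p^m\hO^+$ is pulled back from the \'etale sheaf
$\cO/p^m\cO^+$. Its cohomology on the limit of a tower of covers is therefore
the direct limit of its cohomology on the layers.
\end{itemize}
In particular, $H^i(W,\cO)$ maps to $H^i(W,\Q_p)\otimes C$, and each
$a\in H^1(W,\Q_p)$ has an image $\omega_a\in H^0(W,\Omega^1)$. For a curve
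obtained by base change along $\tau$, these are the maps of the Hodge--Tate
decomposition.

Let $\pi_1(W)\ra T\simeq\Z_p^r$ be surjective, with layers
$\pi_n:W_n\ra W$ and limit $W_\infty$. Let $\cI\subset\Omega^1$ be generated by
the $\omega_a$ for $a\in\Hom(T,\Z_p)$, and let $Z$ be the support of
$\Omega^1/\cI$. Put $d=\dim W$, and let $L_n$ be the image of
$H^d(W_n,\Z_p)\otimes\cO_C$ in $H^d(W_n,\Q_p)\otimes C$.

\begin{lem}\label{approx}
Let $\kappa\in H^d(W,\Q_p)\otimes C$. Assume either that $d=1$ and $Z\neq W$,
or that $d=2$ and $\kappa$ is the Chern class of a line bundle that is trivial
on an open neighbourhood of $Z$. Then for every $m$ there is an $n$ such that
$\pi_n^*\kappa$ is congruent modulo $p^mL_n$ to a class coming from
$H^d(W_n,\cO)$.
\end{lem}

\begin{pf}
Put $\cA=R\lambda_*\hO$. Let $\cB_m$ be the derived direct image of $\cQ_m$
from $W_\infty$ to the topological space $W$. There is a natural map
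$\cA\ra\cB_m$. On cohomology sheaves, the map
$$\Omega^1=\cH^1(\cA)\ra\cH^1(\cB_m)$$
factors through an $\cO$-linear map to the first direct image of $\hO$ from
$W_\infty$. Each $a$ vanishes on $W_\infty$, so this map kills $\cI$.

We first show that the image of $\kappa$ in $H^d(W,\cB_m)$ comes from
$H^d(W,\cH^0(\cB_m))$. If $d=1$, then $Z$ is a finite set of $C$-points. The
stalks of $\cH^1(\cB_m)$ vanish at such points, since an \'etale covering
splits near a $C$-point. So the displayed map is zero, and the assertion
follows.

If $d=2$, then $\kappa$ is locally zero, so it comes from a unique class in
$H^2(W,\tau_{\leq 1}\cA)$. By the same uniqueness, this class vanishes on a
neighbourhood of $Z$. Its image in $H^1(W,\Omega^1)$ therefore dies in
$H^1(W,\Omega^1/\cI)$, and so comes from $H^1(W,\cI)$. It follows that it dies
in $H^1(W,\cH^1(\cB_m))$, which gives the assertion.

Next we show that the image of $\cH^0(\cB_m)$ in $\cH^0(\cB_{m-3})$ is
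contained in the image $\cal J$ of $\varinjlim\pi_{n*}\cO$. A germ at $x\in W$
is represented by an \'etale section $s$ of $\cO/p^m\cO^+$ on $\pi_n^{-1}(U)$,
for some $n$ and some neighbourhood $U$ of $x$. Let $y_i\in W_n$ be the points
above the rank one generalization of $x$, and let $k_i$ be their completed
residue fields. The value of $s$ at $y_i$ is an element of $\bar k_i$ that is
Galois-invariant modulo $p^m$. By Ax's lemma \cite{ax}, it is congruent to an
element of $k_i$ modulo $p^{m-p/(p-1)^2}$, and hence modulo $p^{m-2}$. The
stalk $(\pi_{n*}\cO)_x$ has dense image in $\prod k_i$, so it contains an $f$
congruent to $s$ modulo $p^{m-2}$ at every $y_i$. Then $s\equiv f$ modulo
$p^{m-3}$ at all specializations of the $y_i$, and thus at all points above
$x$. Since $\pi_n$ is closed, the congruence holds above a neighbourhood of
$x$, as required.

The space $W$ has cohomological dimension at most $d$ (\cite{JP}, Proposition
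2.5.8). So
$$\varinjlim H^d(W_n,\cO)\ra H^d(W,{\cal J})$$
is surjective. We conclude that, for some $n$ and some
$\eta\in H^d(W_n,\cO)$, the class $\pi_n^*\kappa-\eta$ vanishes in
$H^d(W_\infty,\cQ_{m-3})$. After increasing $n$, it vanishes in
$H^d(W_n,\cQ_{m-3})$. It then comes from $H^d(W_n,p^{m-3}\hO^+)$, so it lies in
$p^{m-4}L_n$. As $m$ is arbitrary, this proves the lemma.
\end{pf}

\begin{cor}\label{dense}
Let $Y$ and $T$ be as in Section 1, with $T$ a $G$-equivariant quotient on which
$\Th_\tau\neq 0$. Suppose the image of $b\in A_Y\otimes_{\Z_p}C$ in
$V_n(Y)\otimes C$ has weight $1$ at $\tau$ for all large $n$. Then $b=0$.
\end{cor}

\begin{pf}
Put $b'=([t]-1)b$, with $0\neq t\in T$. Its images in the spaces
$V(Y_n)\otimes C$ have weight $1$. They define a functional on
$\varinjlim H^1(Y_n,\Q_p)\otimes C$ which kills each $H^1(Y_n,\cO)$ and is
bounded on the lattices $L_n$, uniformly in $n$. The hypothesis on $\Th_\tau$
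says that some $\omega_a$ is non-zero. So Lemma \ref{approx} applies to each
$Y_k$ with the tower above it, and the functional is zero. Hence $b'=0$. Since
$A_Y$ is torsion-free, $b=0$.
\end{pf}

Let us turn to morphisms. Let $X$ be a smooth connected variety and $Y$ any
hyperbolic curve over $\bK$. Call a homomorphism $\phi:\D_X\ra\D_Y$
{\em geometric} if it is induced, up to conjugation, by a dominant morphism over
$\bK$. When $\phi$ is surjective and $Y'$ is a cover of $Y$, we write $X'$ for
the cover of $X$ with group $\phi^{-1}(\D_{Y'})$.

We say that a property holds for {\em deep} covers if it holds for all covers
dominating a fixed one. For deep $Y'$, the curve $Y'^c$ is non-hyperelliptic of
genus at least $3$. Indeed, a cyclic \'etale triple cover of a proper curve of
genus at least $2$ is non-hyperelliptic, and so is any curve dominating it.

\begin{lem}\label{glue}
Let $\Omega$ be an algebraically closed extension of $\bK$.

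(a) A dominant morphism $X_\Omega\ra Y_\Omega$ is determined by the conjugacy
class of the homomorphism it induces.

(b) Let $\phi$ be surjective. Suppose that, for a cofinal family of Galois
covers $Y'$, we have dominant rational maps $f'$ from $X'_\Omega$ to
$Y'_\Omega$. Suppose they are compatible with the transition maps and satisfy
$f'\circ\delta=\phi(\delta)\circ f'$ for $\delta\in\D_X$. Then $\phi$ is
geometric.
\end{lem}

\begin{pf}
(a) Two such morphisms lift to maps from a common cover of $X$ to a deep cover
$Y'$ that agree on $H_1$. Their difference in the Jacobian of $Y'^c$ is then
constant. A translation preserving a curve of genus at least $2$ in its
Jacobian is trivial, so the lifts are equal.

(b) A rational map from a smooth variety to an abelian variety is a morphism.
So for deep $Y'$, the map $f'$ is a morphism to $Y'^c$, and it descends to
$f:X_\Omega\ra Y^c_\Omega$. Let $y$ be a cusp of $Y$. Since $X'\ra X$ is
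\'etale, the divisor $f^*y$ is divisible by the ramification index of every
$Y'^c$ at $y$. These indices are unbounded, so $f^*y=0$. Thus $f$ maps to $Y$,
and it induces $\phi$ by the equivariance of the $f'$. By (a), it is fixed by
all automorphisms of $\Omega$ over $\bK$, so it is defined over $\bK$.
\end{pf}

\begin{prop}\label{crit}
Let $X$ be a curve and $\phi$ a surjection. Fix $p$ and $\tau$. Suppose that,
for a cofinal family of Galois covers $Y'$, the map $\phi$ induces a
homomorphism $\D_{X'^c}\ra\D_{Y'^c}$, and that
$\phi_*:V(X'^c)\ra V(Y'^c)$ commutes with $\Th_\tau$. Then $\phi$ is geometric.
\end{prop}

\begin{pf}
Work over $C$. Take a deep member of the family, and for the moment write
$X,Y$ for $X'^c,Y'^c$. The map $\phi^*$ is injective on $H^1$ and respects the
Hodge--Tate decompositions. So it gives an injection
$$\psi:H^0(Y,\Omega^1)\ra H^0(X,\Omega^1).$$
On $W=X\times Y$, take the tower with group $T=H_1(Y,\Z_p)$ defined by
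$(\delta_1,\delta_2)\mapsto\delta_2-\phi(\delta_1)$. The sheaf $\cI$ is
generated by the forms $\eta-\psi(\eta)$, for $\eta\in H^0(Y,\Omega^1)$.

The graph of $\phi$ lies in every $\pi_1(W_n)$. Each $W_n$ is a $K(\pi,1)$, so
restriction to the graph gives compatible maps
$$\rho_n:H^2(W_n,\Z_p)\ra H^2(X,\Z_p)\simeq\Z_p.$$
These kill the classes from $H^2(W_n,\cO)$. To see this, pull back to the
cover $X_n\times Y_n$ of $W_n$. There such a class is a sum of products
$\alpha\otimes\beta$, with $\alpha\in H^1(X_n,\cO)$ and $\beta\in H^1(Y_n,\cO)$.
The hypothesis passes to $Y_n$ from any member of the family dominating it, so
$\phi^*\beta\in H^1(X_n,\cO)$. The restriction $\alpha\cup\phi^*\beta$ to the
graph therefore comes from $H^2(X_n,\cO)=0$.

Suppose some point $x\in X$ is not in the image of $Z$. The line bundle of the
fibre $\{x\}\times Y$ is then trivial near $Z$, and its class $\kappa$ has
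$\rho_0(\kappa)=1$. But Lemma \ref{approx} gives
$\rho_0(\kappa)=\rho_n(\pi_n^*\kappa)\in p\cO_C$ for some $n$. This is a
contradiction, so $Z$ maps onto $X$.

In other words, for each $x$ there is a $y$ such that the functionals
$\eta\mapsto\psi(\eta)(x)$ and $\eta\mapsto\eta(y)$ are linearly dependent. So
the map from $X$ to projective space defined by $\psi$ lands in the canonical
image of $Y$. It is non-constant because $\psi$ is injective. We obtain a
dominant map $f':X\ra Y$, characterized by
$$f'^*(\eta_1/\eta_2)=\psi(\eta_1)/\psi(\eta_2).$$
As the cover varies, the maps $\psi$ commute with pull-back and with deck
transformations. Hence so do the maps $f'$, and Lemma \ref{glue} applies.
\end{pf}

\section{Proof of the theorems}

Theorem \ref{t1} is a special case of Theorem \ref{t2}. Indeed, let $K$ be a
number field and $L'\neq\bK$ a Galois extension. Then $G_{L'}$ is infinite, for
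otherwise $L'$ would be real closed and would have no automorphisms. And the
Galois group of a number field acts faithfully, by outer automorphisms, on the
fundamental group of any hyperbolic curve over it (\cite{matsumoto}, and
\cite{HM}, Theorem C).

So consider Theorem \ref{t2}. Enlarging $K$ inside $L$, we may assume that $X$
and $Y$ are defined over $K$. Put $N=G_{L'}$, a closed normal subgroup of $G$.
Injectivity of (\ref{hom}) is Lemma \ref{glue}(a). For surjectivity, let $\Phi$
be an open homomorphism over $G_L$, with restriction $\phi$ to $\D_X$.

It is enough to prove that $\phi$ is geometric. For the resulting morphism $f$
is then fixed by $G_L$, again by Lemma \ref{glue}(a). Moreover, $\pi_1(f)$ is
conjugate to $\Phi$, because open subgroups of $\D_Y$ have trivial centralizer
in $\D_Y$. From now on we use only the restriction of $\Phi$ over $N$. It shows
that $\phi$ commutes with $N$ up to inner automorphisms. After enlarging $K$,
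the same holds for $\phi:\D_{X'}\ra\D_{Y'}$ on any given pair of covers.

Let $T$ be a torsion-free $G$-equivariant quotient of the first $\Z_p$-homology
of a proper curve of genus at least $2$. Call $T$ {\em admissible} if it has
rank at least $2$, satisfies (\ref{free}), and has $\Th_\tau\neq 0$ for all
$\tau$. Call $T$ {\em good} if $T\otimes C$ is a non-zero sum of
$\fg$-submodules, each of which is irreducible under $\fn$ and has both weights
at every $\tau$. A good quotient is admissible. Both properties pass to further
covers, on replacing $T$ by the image of their homology.

If $T$ is good and $V$ is the rational Tate module of any abelian variety, then
\begin{equation}\label{schur}
\mbox{every $\fn$-linear map $T\otimes\Q\ra V$ or $V\ra T\otimes\Q$ commutes
with every $\Th_\tau$.}
\end{equation}
Indeed, let $U$ be one of the summands of $T\otimes C$, and put
$M=\Hom_{\fn}(U,V\otimes C)$. Then $U\otimes M$ is a $\fg$-submodule of
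$V\otimes C$. Its weights lie in $\{0,1\}$ and both weights occur in $U$, so
$\Th_\tau$ is zero on $M$. By semi-simplicity, the maps in the other direction
form the dual of $M$.

The theorem will follow from two claims.

\begin{claim}\label{c1}
Let $X_0$ and $Y_0$ be proper curves of genus at least $2$, and let $T$ be an
admissible quotient for $Y_0$.

(i) Let $H\subset G$ be a closed normal subgroup containing $N$ and an open
subgroup of every $I_\tau$. Let $\D_{X_0}\ra T$ be an $H$-equivariant
surjection. If $e\in\Hom_\La(A_{X_0},A_{Y_0})$ satisfies $g(e)\in[T]e$ for all
$g\in N$, then the same holds for all $g$ in an open subgroup of each $I_\tau$.

(ii) If $b\in A_{Y_0}$ satisfies $gb\in[T]b$ for all $g\in N$, then $b=0$.
\end{claim}

\begin{claim}\label{c2}
Let $p$ be any prime. Replace $N$ by the kernel of the $p$-adic cyclotomic
character on $N$. Then $Y'^c$ has a good quotient for every deep cover $Y'$ of
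$Y$.
\end{claim}

Assume these for now. We view $\phi$ as a surjection onto the group of a cover
of $Y$, and consider only covers $Y'$ of this one. Suppose first that $X$ is a
curve.

We begin with the cusps. Let $Y'^c$ have genus at least $2$. Let $\gamma$
generate a cuspidal inertia group in $\D_{X'}$, and suppose that its image
generates a subgroup $J\neq 1$ of $\D_{Y'^c}$. Choose an open normal subgroup
$R$ of $\D_{Y'^c}$ and a prime $p$ dividing the order of $JR/R$. Then $\gamma$
has non-zero image in the torsion-free group $H_1(JR,\Z_p)$. Replacing $Y'$ by
a deep cover and $\gamma$ by a power, we may assume that $Y'^c$ has a good
quotient $T$, and that $\gamma$ has non-zero image in $H_1(Y'^c,\Z_p)$.

An element of $G$ sends $\gamma$ to a conjugate of its power by the cyclotomic
character. So, with $N$ as in Claim \ref{c2}, the image of $\gamma$ in $T$ is
$N$-invariant, hence zero. Thus $\gamma$ defines a non-zero $b\in A_{Y'^c}$,
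and $gb\in[T]b$ for $g\in N$. This contradicts Claim \ref{c1}(ii). Therefore
$\phi$ induces a map $\D_{X'^c}\ra\D_{Y'^c}$ for each such $Y'$.

Now fix $p$ and a deep cover $Y'$. Put $X_0=X'^c$ and $Y_0=Y'^c$, and let $T$
be a good quotient for $Y_0$. Through $\phi$, we get an $N$-equivariant
surjection $\D_{X_0}\ra T$, and with it a map
$$u:V(X_0)\ra T\otimes\Q.$$
Let $H$ be the kernel of the action of $G$ on $\Hom_N(V(X_0),T\otimes\Q)$. It
is normal, contains $N$, and fixes $u$. By (\ref{schur}), it contains an open
subgroup of every $I_\tau$. Inner automorphisms act on $A_{Y_0}$ through $[T]$,
so Claim \ref{c1}(i) applies to the map $e:A_{X_0}\ra A_{Y_0}$ induced by
$\phi$.

The image of $A_{X_0}$ in $V(X_0)$ spans $\ker u$, and $[T]$ acts trivially on
$V(Y_0)$. It follows that $\phi_*:V(X_0)\ra V(Y_0)$ commutes with $\Th_\tau$ on
$\ker u$. Let $s$ be an $\fn$-linear section of $u$. By (\ref{schur}), both $s$
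and $\phi_*s$ commute with $\Th_\tau$. So $\phi_*$ commutes with $\Th_\tau$ on
all of $V(X_0)$. By Proposition \ref{crit}, $\phi$ is geometric.

For $X$ of higher dimension, let $D$ run over the general linear curve sections
of an affine open subset of $X$, defined over $\bK$. By the Lefschetz theorem,
$\D_D\ra\D_X$ is surjective. The case of curves gives morphisms
$f_{D'}:D'\ra Y'$ inducing $\phi$. Over $\mathbb{C}$, the restriction
$H^1(X',\Q)\ra H^1(D',\Q)$ is an injection of mixed Hodge structures. After
tensoring with $\Q_p$, the map $f_{D'}^*$ factors through it by way of
$\phi^*$. So $\phi^*:H^1(Y'^c)\ra H^1(X')$ is defined over $\Q$ and preserves
the Hodge filtration. This gives a map
$$\psi:H^0(Y'^c,\Omega^1)\ra H^0(X',\Omega^1)$$
that restricts to $f_{D'}^*$ on every $D'$.

Evaluation of these forms defines a rational map from the projectivized tangent
bundle of $X'$ to projective space, linear on the fibres. The tangent lines of
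the curves $D'$ are dense, so for deep $Y'$ it lands in the canonical image of
$Y'^c$. This curve contains no line, so the map factors through a dominant
rational map from $X'$ to $Y'$. These maps are compatible and equivariant
because the $\psi$ are. Lemma \ref{glue} completes the proof of the theorem,
subject to the two claims.

\medskip
\begin{pf}[Proof of Claim \ref{c1}]
(i) Apply Proposition \ref{fin} to $e$ in $M=\Hom_\La(A_{X_0},A_{Y_0})$, to get
$E$ and $\tilde H$. Since $E$ is finite-dimensional, the map
$$E\ra\Hom(V_n(X_0),V_n(Y_0))$$
is injective for all large $n$. As $p^nT$ acts trivially on the target, the
image is stable under an open subgroup of $H$, and hence under $\fh$. Now
$\fh\otimes C$ contains every $\Th_\tau$. So $\Th_\tau$ acts on $E\otimes C$,
independently of $n$. The action is semi-simple, with eigenvalues in
$\{-1,0,1\}$.

An eigenvector with eigenvalue $1$ takes values of weight $1$ at every large
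level. By Corollary \ref{dense}, it is zero. So for every $\tau$ the
eigenvalues lie in $\{-1,0\}$.

On the other hand, apply Lemma \ref{conj} to $V_n(X_0)\oplus V_n(Y_0)$. The
ideal $\fh$ is the sum of its central part and of
$\fh\cap[\fg,\fg]=[\fh,\fh]$. Hence
$$\Th_\tau+\Th_{\tau'}\in 1+[\fh,\fh]\otimes C.$$
Scalars act as zero on $E$, so the traces of $\Th_\tau$ and $\Th_{\tau'}$ on
$E\otimes C$ add up to zero. Thus all the eigenvalues are zero. By Sen's
theorem, an open subgroup of $I_\tau$, lifted to $\tilde H$, acts trivially on
$E$. This is the assertion.

(ii) Apply Proposition \ref{fin} to $b$ in $M=A_{Y_0}$, with $H=G$. Now $E$ is
a $\fg$-submodule of $V_n(Y_0)$ for large $n$. By Corollary \ref{dense}, every
$\Th_\tau$ vanishes on it. But $\Th_\tau+\Th_{\tau'}$ has trace $\dim E$, by
Lemma \ref{conj}. So $E=0$.
\end{pf}

\begin{pf}[Proof of Claim \ref{c2}]
We first find an admissible quotient. Let $N'\subset N$ be the kernel of the
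$p$-adic cyclotomic character. Suppose that $N'$ has finite image on $V(Y'^c)$
for every characteristic cover $Y'$. For $g\in N$, the commutators of $g$ with
$G$ lie in $N'$. By continuity, $g$ commutes on each $V(Y'^c)$ with an open
subgroup of $G$, and hence with $\Th_\tau$. By Proposition \ref{crit}, the
automorphism $g$ of $\D_Y$ is geometric. But $Y$ has only finitely many
dominant endomorphisms, while $N$ has infinite image in $\Out(\D_Y)$.

So $N'$ has infinite image on $V=V(Y_0)$ for some $Y_0=Y'^c$ of genus at least
$2$. Replace $N$ by $N'$. Then $V=V^{\fn}\oplus\fn V$, and the sum is
orthogonal for the Weil pairing. Hence $V/V^{\fn}$ is non-zero and symplectic,
and half of its weights equal $1$ at every $\tau$. The image $T_0$ of
$H_1(Y_0,\Z_p)$ in it is admissible.

Next we construct a cover whose monodromy has rank one on many eigenspaces.
Choose a prime $\ell\neq p$ and an embedding $w:\bK\ra\bar\Q_\ell$ at which
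$Y_0$ has good reduction. Choose also an odd prime $q\neq p,\ell$. All
reductions below are stable reductions at $w$.

The $\ell$-rank of the special fibre is at most the genus. So some
$\Z/\ell$-cover of $Y_0$ does not extend to an \'etale cover of the smooth
model. This cover has singular reduction. Otherwise its group would act
faithfully on a smooth special fibre, the quotient map would be generically
\'etale there, and it would be \'etale by purity. After a further cover of
degree prime to $\ell$, we get a curve $Y_1$ with singular reduction, all of
whose components have positive geometric genus (\cite{M3}, Remark 1.1.5).

Take an \'etale $\Z/q$-cover of this special fibre that is connected over the
normalization of each component, and lift it to $Y_2\ra Y_1$. The edges of the
dual graph $\Gamma$ of $Y_2$ come in bundles of $q$ with the same end points.
Orient the edges of each bundle alike. Label those of one bundle
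$0,1,\ldots,q-1$, and give all other edges the label $1$. This is a cycle in
$H_1(\Gamma,\F_q)$. The residue map $H^1(Y_2,\mu_q)\ra H_1(\Gamma,\F_q)$ is
surjective. So there is a $\Z/q$-cover $S\ra Y_2$ whose reduction is ramified
at all nodes but exactly one. In particular, each component contains a ramified
node.

Let $T$ be the image of $\D_S$ in $T_0$. It is admissible, and it is also the
image of $\D_{Y_2}$. The layer $S_n$ is Galois over $Y_2$ with group
$\Z/q\times T/p^nT$. Enlarge $K$ so that $S$ has stable reduction and $Y_0$ has
good reduction over it, and so that the action of $\Z/q$ is defined over it.
Then $I_w$ acts trivially on $T$. The tower over $S$ is pulled back from
\'etale covers of the smooth model of $Y_0$, and $S\ra Y_0$ extends to stable
models (\cite{LL}, Proposition 4.4). Hence every $S_n$ extends to an \'etale
cover of the stable model of $S$, over the maximal unramified extension.

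Choose $\sigma\in I_w$ on which the $p$-adic tame character is non-zero. Let
$\theta$ be a character of $\Z/q\times T/p^nT$ that is non-trivial on $\Z/q$.
By the Picard--Lefschetz formula, $(\sigma-1)^2=0$ on $V(S_n)$. Its rank on the
$\theta$-eigenspace is the multiplicity of $\theta$ in the first homology of the
dual graph of $S_n$. In that graph, $\Z/q$ fixes every vertex, and it fixes
every oriented edge outside one free orbit of edges. Therefore
\begin{equation}\label{one}
\mbox{$\sigma-1$ has rank one on the $\theta$-eigenspace of $V(S_n)\otimes C$.}
\end{equation}

Let $\epsilon\in\Z_p[\Z/q]$ be the idempotent of the non-trivial characters,
and put
$$\nu=\epsilon(\sigma-1)\in\End_\La(A_S).$$
Fix $n\geq 1$, and let $\fg$ be the Lie algebra attached to the Tate module
$P_n=\epsilon V_n(S)$. On $P_n$, the operator $\nu=\log\sigma$ is a non-zero
nilpotent element of $\fg$, so it lies in $[\fg,\fg]$. Let $\fs$ be any simple
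ideal of $\fg\otimes C$ in which $\nu$ has a non-zero component. Inside one of
the $\theta$-eigenspaces, choose an irreducible $\fg\otimes C$-module $U$ on
which $\fs$ acts non-trivially. Write
$$U=U_1\otimes U_2,\qquad \nu=\nu_1\otimes 1+1\otimes\nu_2,$$
according to $\fs$ and its complementary ideal. Here $\nu_1\neq 0$. The
operator $\nu_2$ is nilpotent, so it has conjugates tending to zero. The rank of
$\nu$ on $U$ is thus at least $\dim U_2$, and (\ref{one}) gives $\dim U_2=1$.
That is, $U$ is irreducible under $\fs$, and $\nu\neq 0$ on $U$. By Lemma
\ref{toric}, it has both weights at every $\tau$.

In particular, $\Th_\tau$ has a non-zero component in $\fs$. The span of all
the $\Th_\tau$ is stable under $G$, so it is an ideal, and it contains $\fs$.
Hence $\nu$ does not commute with all the $\Th_\tau$. By Claim \ref{c1}(i),
applied with $H=G$ and both curves equal to $S$, it follows that $\nu$ does not
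commute with $N$ on $A_S$. So we may choose $n$ such that $\nu$ does not commute
with $N$ on $P_n$.

For $g\in N$, we have $({\rm Ad}\,g-1)\fg\subset\fn$. Hence $N$ acts trivially
on the sum of the simple ideals of $\fg\otimes C$ not contained in
$\fn\otimes C$. The element $\nu$ cannot lie in that sum. We may therefore take
$\fs\subset\fn\otimes C$ above, and then $U$ is irreducible under $\fn$.

Finally, take an irreducible $\fg$-quotient of $P_n$ over $\Q_p$ that has $U$
as a constituent. Its constituents are conjugate over $\Q_p$, so each is
irreducible under $\fn$ and has $\nu\neq 0$. By Lemma \ref{toric}, each has both
weights at every $\tau$. After enlarging $K$, the image of $H_1(S_n,\Z_p)$ in
this quotient is good. Since $S_n$ is the compactification of a cover of $Y$,
the claim follows.
\end{pf}

\end{document}
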